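\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,mathrsfs}
\usepackage{hyperref}
\hypersetup{colorlinks=true}

\title[Topological bounds for the canonical index]{Topological bounds for the canonical index in dimensions four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{stepa}{Step}
\newtheorem{stepb}{Step}
\newtheorem{stepc}{Step}
\newtheorem{stepd}{Step}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
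\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}
\maketitle

\begin{abstract}
We bound the Cartier index of the canonical divisor on every variety that occurs in a minimal model program of a smooth projective fourfold or fivefold $X$. For fourfolds the index at each point is at most $2\rho(X)-1$. For fivefolds the bound depends only on $\rho(X)$ and $b_{4}(X)$. It follows that the canonical ring of a smooth projective variety of general type of dimension at most five is generated in degrees bounded by its Betti numbers.
\end{abstract}
\tableofcontents

\section{Introduction}
All varieties are defined over $\C$.

Existence theorems for good minimal models, from \cite{bchm} and the special relative programs of \cite{has-special} to the general results announced in \cite{oai1,oai2}, give finitely generated canonical rings. They do not say how singular the models are, or in which degrees the generators lie. We show that in dimensions four and five both are controlled by the topology of the initial variety. The \emph{index} of a point $y\in Y$ is the least $r>0$ such that $rK_{Y}$ is Cartier at $y$.

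\begin{thm}\label{thm4}
Let $X$ be a smooth projective variety of dimension at most four, and let $X\dashrightarrow Y$ be any finite sequence of steps of a $K_{X}$-MMP.

Then every point of $Y$ has index at most $2\rho(X)-1$.
\end{thm}

\begin{thm}\label{thm5}
Let $X$ be a smooth projective fivefold. Put $\rho=\rho(X)$ and $N=\rho\,(b_{4}(X)+\rho)$, and define $I_{0}=(2N)!$ and $I_{l+1}=(16NI_{l})!$. Let $X\dashrightarrow Y$ be any finite sequence of steps of a $K_{X}$-MMP.

Then $I_{\rho-1}K_{Y}$ is Cartier.
\end{thm}

Neither theorem assumes that $K_{X}$ is pseudo-effective or that the MMP is run with scaling. Equality holds in Theorem \ref{thm4} for the contraction of $\PP_{\PP^{3}}(\cO\oplus\cO(3))$ onto $\PP(1,1,1,1,3)$. The main application is an effective form of finite generation.

\begin{cor}\label{corgen}
Let $X$ be a smooth projective variety of general type of dimension $n\leq5$. There is an explicit positive integer $m$, depending only on $\rho(X)$ if $n\leq4$ and only on $\rho(X)$ and $b_{4}(X)$ if $n=5$, such that
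\begin{enumerate}
\item $\bigoplus_{l\geq0}H^{0}(X,lK_{X})$ is generated in degrees at most $m$,
\item $|mK_{Y}|$ is base point free on a minimal model $Y$ of $X$, and
\item $m\cdot\operatorname{vol}(K_{X})$ is an integer.
\end{enumerate}
In particular, the volumes of such varieties with given $b_{2}$ and $b_{4}$ form a discrete subset of $\mathbb{R}$.
\end{cor}

The closest earlier work is that of Cascini and Zhang \cite{cz}, who obtained bounds of this kind for threefolds in terms of the Picard number. Such bounds rest on the fact that a terminal threefold point of index $r$ has divisors of discrepancies $1/r,\dots,(r-1)/r$ \cite{kawamata,shokurov}. That fact was proved using the classification of terminal threefold singularities, and there is no classification in higher dimension. In every dimension, Han, Qi and Zhuang \cite{hqz} bounded the index along the programs that start from a \emph{fixed} variety of general type. Their bound comes from local volumes and is not topological. For related work on termination, see \cite{hlz,has-term,ji}.

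In place of the classification we use the following local inequality. We write $A_{X}(E)$ for the log discrepancy of a prime divisor $E$ over $X$.

\begin{prop}\label{propage}
Let $X$ be an $n$-dimensional variety with canonical singularities, and let $x\in X$ be a closed point of index $r$. Let $S\subset\Q_{\geq0}$ be the additive monoid generated by the numbers $A_{X}(E)$, where $E$ is exceptional over $X$ and its center contains $x$.

Then for each $k\in\Z$ there are $a,a'\in S$ such that
$$a\equiv\frac{k}{r},\quad a'\equiv-\frac{k}{r}\pmod{\Z},\qquad a+a'\leq n.$$
\end{prop}

For quotient singularities this comes from the inequality $\operatorname{age}(g)+\operatorname{age}(g^{-1})\leq n$. In general we construct annuli in the smooth locus of $X$ which have prescribed monodromy in the index one cover and degenerate to two discs through $x$. We then count parameters. The construction uses Z.~Xu's recent theorem on free curves in klt Fano varieties \cite{zxu}. Rational curves on Fano orbifolds were used to bound discrepancies of cones by Li and Zhou \cite{lizhou}, and the related bound $\operatorname{mld}\leq n$ is the subject of \cite{landi}. Our parameter spaces are modeled on those of Grinberg--Kazhdan and Drinfeld \cite{gk,drinfeld}, and the count on the codimension formula of \cite{elm}.

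Theorem \ref{thm4} follows quickly from Proposition \ref{propage}. For Theorem \ref{thm5} we must also count the divisors whose log discrepancy is slightly larger than two. They come from subvarieties of $X$ of codimension two. The classical arguments with difficulty and cycle classes \cite{kmm,ahk} bound the number of \emph{steps} that remove such subvarieties, but one step can remove several whose classes are linearly dependent. We control the relations among them by a Hodge theoretic estimate (Lemma \ref{lemweight}).

The method stops at dimension five. In dimension six one would have to count divisors of log discrepancy up to three, and there can be infinitely many. We obtain no bound in dimension six or more, and we make no claim about termination of flips.

Section \ref{sec2} fixes notation and lists the results we quote. Section \ref{sec3} proves Proposition \ref{propage}, and Section \ref{sec4} contains the global estimates. The theorems and the corollary are deduced in Section \ref{sec5}.

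\section{Preliminaries}\label{sec2}

\subsection{Notation and definitions}
Our terminology follows \cite{km98}. A klt variety has $\Q$-Cartier canonical divisor. Cohomology has rational coefficients unless others are indicated. An \emph{arc} is a germ of a holomorphic map from $(\C,0)$, and $\zeta_{M}=e^{2\pi i/M}$. A map on a closed disc or annulus is \emph{holomorphic} if it is so on a neighborhood.

\begin{say}[Steps of an MMP]\label{saymmp}
A \emph{step} is an extremal divisorial contraction or flip. Let
$$X=X_{0}\dashrightarrow X_{1}\dashrightarrow\cdots\dashrightarrow X_{i}=Y$$
be steps of a $K_{X}$-MMP with $X$ smooth and projective. Each $X_{j}$ is terminal and $\Q$-factorial, and at most $\rho(X)-1$ divisors are contracted. If $f\colon X_{j}\to X_{j+1}$ contracts $D$ and $K_{X_{j}}=f^{*}K_{X_{j+1}}+\delta D$, we call $\delta>0$ the \emph{discrepancy} of the contraction.

Let $U\subset X$ be the open set of points that never enter an exceptional locus. It is also an open subset of $Y$, with complement of codimension at least two. We have $A_{X}(E)\leq A_{Y}(E)$ for every $E$, with strict inequality exactly when the center of $E$ lies outside $U$ \cite[Lemma 3.38]{km98}.

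Since $X$ is smooth, $A_{X}(E)$ is a positive integer. It equals $1$ only for divisors on $X$. It equals $2$ only for the divisors $E_{\Gamma}$ obtained by blowing up the generic point of a subvariety $\Gamma\subset X$ of codimension two.
\end{say}

\subsection{Free curves and degenerations to cones}
A morphism $f$ from $\PP^{1}$ to a smooth variety is \emph{free} if it is nonconstant and the pullback of the tangent bundle is globally generated.

\begin{thm}[{\cite[Theorem 1.1]{zxu}}]\label{thmfree}
For every klt Fano variety $P$ of positive dimension there is a free morphism $\PP^{1}\to P_{\reg}$.
\end{thm}

\begin{say}[Koll\'ar components]\label{saycone}
Let $X$ be an affine klt variety of dimension $n\geq2$, and let $g$ be an automorphism of finite order fixing a closed point $x$. There is a $g$-invariant Koll\'ar component $E$ over $x$, obtained by pulling one back from the quotient pair (\cite[Lemma 1]{cxu}, \cite[Section 2]{lixu}). Put
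$$\mathfrak{a}_{i}=\{f\in\cO(X)\mid\ord_{E}f\geq i\},\qquad \cX=\operatorname{Spec}\bigoplus_{i\in\Z}\mathfrak{a}_{i}\tau^{-i},$$
and let $\pi\colon\cX\to X$ be the natural morphism. The function $\tau$ is flat, and $(\pi,\tau)$ identifies $\{\tau\neq0\}$ with $X\times\C^{*}$. The fiber $C=\{\tau=0\}$ is a klt variety, $\pi(C)=x$, and $\operatorname{Proj}\cO(C)=E$ \cite[Section 2]{lixu}.

The grading gives a $\Gm$-action on $\cX$ commuting with $g$. The map $\pi$ is invariant, $\tau$ has weight $-1$, and $\cO(C)$ is positively graded. The variety $E$ is log Fano, hence rationally connected. So $g$ has a fixed point on $E$, by the holomorphic Lefschetz formula on an equivariant resolution.
\end{say}

\section{Discs and annuli in klt varieties}\label{sec3}
In this section $X$ is an affine klt variety of dimension $n$, and $W\subset X$ is a Zariski closed subset of codimension at least two containing $\Sing X$. We fix a finite surjective morphism $p\colon X\to\C^{n}$ and a nonzero polynomial $\beta$ on $\C^{n}$ such that $p$ is \'etale over $\{\beta\neq0\}$ and $\beta\circ p$ vanishes on $W$.

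\begin{defn}
A holomorphic germ $(\C,t_{0})\to X$ \emph{moves off $W$} if, on some disc around $t_{0}$, it is a uniform limit of holomorphic maps to $X\setminus W$.
\end{defn}

This property is invariant under reparametrization. The first lemma shows that local movements can be patched.

\begin{lem}\label{lempatch}
Let $\cA\subset\C$ be a closed disc or annulus, and let $f\colon\cA\to X$ be holomorphic. Suppose that $\beta\circ p\circ f$ has no zero on $\partial\cA$ and has $m$ zeros in $\cA$, counted with multiplicity. Suppose that every germ of $f$ moves off $W$.

Then $f$ is a uniform limit of holomorphic maps $f_{i}\colon\cA\to X\setminus W$ such that $p\circ f_{i}-p\circ f$ is a polynomial map of degree less than $m$.
\end{lem}

\begin{proof}
Let $y$ range over a relatively compact open subset of $X$ containing $f(\cA)$, and let $h\in\C^{n}$ be small. Taylor's formula gives
$$\beta\bigl(p(y)+\beta(p(y))h\bigr)=\beta(p(y))\bigl(1+O(|h|)\bigr).$$
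If $\beta(p(y))\neq0$, the segment from $p(y)$ to $p(y)+\beta(p(y))h$ therefore stays in $\{\beta\neq0\}$. Let $\theta(y,h)$ be the end point of its lift starting at $y$. The map $\theta$ is holomorphic, and it is bounded because $p$ is finite. By normality it extends across $\{\beta\circ p=0\}$. There $\theta(y,h)=y$, since $\theta(y,\cdot)$ takes values in a fiber of $p$. Thus $y\notin W$ implies $\theta(y,h)\notin W$.

Choose small disjoint closed discs $D_{j}$ around the zeros of $\beta\circ p\circ f$, and holomorphic maps $f_{j,i}\colon D_{j}\to X\setminus W$ converging to $f$. For large $i$, the zeros of the functions $\beta\circ p\circ f_{j,i}$ together form the divisor of a monic polynomial $q_{i}$ of degree $m$. Let $r_{i}$ be the polynomial map of degree less than $m$ that is congruent to $p\circ f_{j,i}-p\circ f$ modulo $q_{i}$ on every $D_{j}$. Hermite's integral formula shows that $r_{i}\to0$. The map
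$$h_{j,i}=\frac{p\circ f+r_{i}-p\circ f_{j,i}}{\beta\circ p\circ f_{j,i}}$$
is holomorphic on $D_{j}$ and tends to $0$ by the maximum principle. Hence $\theta(f_{j,i},h_{j,i})$ lifts $p\circ f+r_{i}$ on $D_{j}$, is close to $f$, and avoids $W$.

Outside the interiors of the $D_{j}$, the map $p\circ f+r_{i}$ has a unique lift close to $f$, because $p$ is \'etale there. This lift also avoids $W$. By uniqueness the lifts glue to the required $f_{i}$.
\end{proof}

In the next lemma we use the notation of \ref{saycone}, and assume that $x\in W$. Let $\cW\subset\cX$ be the closure of $W\times\C^{*}$. The set $C^{\rm bad}=\Sing C\cup(\cW\cap C)$ is $\Gm$-invariant and has codimension at least two in $C$.

\begin{lem}\label{lemcone}
There are an integer $d>0$ and a dense $\Gm$-invariant open subset $C^{\circ}\subset C\setminus C^{\rm bad}$ with the following property. If $\alpha$ is an arc in $\cX$ such that $\alpha(0)\in C^{\circ}$ and $\ord(\tau\circ\alpha)$ is a finite multiple of $d$, then $\pi\circ\alpha$ moves off $W$.
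\end{lem}

\begin{proof}
Let $P=\operatorname{Proj}\cO(C)[z_{1},z_{2}]$, where $z_{1},z_{2}$ have degree one. The cone $C\times\C^{2}$ is klt, and $\Gm$ acts freely outside $C\times\{0\}$, which has codimension two. Hence $P$ is a klt Fano variety \cite{seifert}.

By Theorem \ref{thmfree} and \cite[II.3.7]{kollar-rc}, there is a free morphism $f$ from $\PP^{1}$ to the open subset
$$\bigl((C\setminus C^{\rm bad})\times(\C^{2}\setminus0)\bigr)/\Gm\subset P,$$
whose complement has codimension at least two. Let $d=\deg f^{*}\cO_{P}(1)>0$. Lifting $f$ to the cone and projecting to $C$, we get
$$F\colon\C^{2}\setminus0\to C\setminus C^{\rm bad},\qquad F(\lambda v)=\lambda^{d}\cdot F(v).$$
The equivariant bundle $F^{*}T_{C}$ descends to a bundle $\mathcal{E}$ on $\PP^{1}$. The Euler sequence $0\to\cO\to\mathcal{E}\oplus\cO(d)^{2}\to f^{*}T_{P}\to0$ shows that $\mathcal{E}$ is nef. As $f$ ranges over its free deformations and $F$ over their lifts, the points $F(1,0)$ cover a dense invariant open set $C^{\circ}$.

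Let $\alpha$ be as in the statement. After reparametrizing, $\tau\circ\alpha=t^{m}$ with $m=ld$. Choose $F$ with $F(1,0)=\alpha(0)$, and replace it by $F(v_{1}^{l},v_{2}^{l})$. Then $F$ has degree $m$, and the new bundle $\mathcal{E}$ is still nef.

Let $T=(\C^{2}\setminus0)\times\C$ have coordinates $(v_{1},v_{2},\sigma)$ of weights $(1,1,-1)$, and let $T_{k}=\{\sigma^{k+1}=0\}$. We construct compatible morphisms $F_{k}\colon T_{k}\to\cX$, equivariant with respect to $\lambda\mapsto\lambda^{m}$, such that
$$F_{0}=F,\qquad\tau\circ F_{k}=\sigma^{m},\qquad F_{k}(v_{1},0,\sigma)=v_{1}^{m}\cdot\alpha(v_{1}\sigma).$$
Given $F_{k-1}$, the morphism $F_{k}$ is prescribed modulo the square zero ideal $(v_{2}\sigma^{k})$. Since $\tau$ is smooth along the image of $F$, extensions exist on the slices $\{v_{1}=1\}$ and $\{v_{2}=1\}$. They determine equivariant extensions on $\{v_{1}\neq0\}$ and $\{v_{2}\neq0\}$. The obstruction to gluing lies in $H^{1}(\PP^{1},\mathcal{E}(k-1))=0$. So all $F_{k}$ exist.

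The invariant functions on $T_{k}$ are generated by $t=v_{1}\sigma$ and $\epsilon=v_{2}\sigma$. The morphisms $\pi\circ F_{k}$ therefore define
$$\widehat{G}\colon\operatorname{Spec}\C[[t,\epsilon]]\to X,\qquad\widehat{G}(t,0)=\pi(\alpha(t)).$$
If $\phi\in\cO(X)$ has initial form $\bar{\phi}\in\cO(C)$ of degree $i$, then $\widehat{G}^{*}\phi$ is the sum of the form $\bar{\phi}(F(t,\epsilon))$ of degree $mi$ and terms of higher degree. The initial forms of the ideal of $W$ define $\cW\cap C$, which $F$ avoids. So there are finitely many $\phi$ vanishing on $W$ for which the forms $\bar{\phi}\circ F$ have no common zero on $\PP^{1}$.

Write $\widehat{G}=\pi(\alpha(t))+\epsilon\widehat{G}_{1}$ in an affine embedding of $X$, and apply Artin approximation \cite{artin} to $\widehat{G}_{1}$. We get a convergent $G\colon(\C^{2},0)\to X$ with $G(t,0)=\pi(\alpha(t))$ that agrees with $\widehat{G}$ to high order. The functions $G^{*}\phi$ have the same leading forms, so $G^{-1}(W)=\{0\}$. The maps $G(\cdot,\epsilon)$ with $\epsilon\neq0$ avoid $W$ and converge to $\pi\circ\alpha$.
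\end{proof}

\begin{lem}\label{lemequiv}
Let $g$ be an automorphism of $X$ of finite order fixing a closed point $x$, and let $H\subsetneq X$ be Zariski closed.

Then there are $M>0$ and an arc $\gamma$ with $\gamma(0)=x$ such that $\gamma(\zeta_{M}t)=g(\gamma(t))$, the arc $\gamma$ is not contained in $H$, and $\gamma$ moves off $W$.
\end{lem}

\begin{proof}
Replacing $\gamma(t)$ by $\gamma(t^{l})$ replaces $M$ by $lM$. So once the lemma is known, $M$ can be taken as divisible as we like.

If $x$ is a smooth point, choose analytic coordinates in which $g$ is diagonal with entries $\zeta_{M}^{e_{j}}$, where $e_{j}>0$. Take $\gamma(t)=(t^{e_{j}}h_{j}(t^{M}))_{j}$ for general polynomials $h_{j}$. A general small translate of $\gamma$ avoids $W$, because $W$ has codimension at least two.

We may therefore assume that $x$ is singular, so that $n\geq2$ and $x\in W$. We use induction on $n$. Enlarge $H$ so that it contains $\{\beta\circ p=0\}$, and let $\mathcal{H}\subset\cX$ be the closure of $H\times\C^{*}$. Take $d$ and $C^{\circ}$ from Lemma \ref{lemcone}, and shrink $C^{\circ}$ to make it $g$-invariant.

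\begin{stepa}
We construct a flow that pushes $C$ into the other fibers of $\tau$.

The functions $\xi(\tau)$, for regular vector fields $\xi$ on $\cX$, form a homogeneous ideal. It is the unit ideal wherever $\tau$ is smooth. Intersect it with the ideal of $\cW\cup\Sing C$. The zero set of the intersection meets $C$ in $C^{\rm bad}$. By homogeneous prime avoidance in $\cO(C)$, the intersection contains a homogeneous element $\eta$ that does not vanish on $C$ or on any divisorial component of $C\setminus C^{\circ}$. Taking the product of its translates, we make $\eta$ invariant under $g$.

Choose a homogeneous $g$-invariant vector field $\xi_{0}$ with $\xi_{0}(\tau)=\eta$. Let $\varphi_{h}$ be the local flow of $\xi=\eta^{2d-1}\xi_{0}$. It fixes $\{\eta=0\}$ pointwise. Since $\xi(\eta)\in(\eta)$ and $\xi(\tau)=\eta^{2d}$, for small $h$ we have
\begin{equation}\label{eqflow}
\eta\circ\varphi_{h}=\eta\cdot(\text{unit}),\qquad\tau\circ\varphi_{h}=\tau+h\,\eta^{2d}\cdot(\text{unit}).
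\end{equation}
\end{stepa}

\begin{stepa}
We construct $\gamma$.

Let $y\in C$ be a point, other than the vertex, lying over a fixed point of $g$ on $E$. There is a root of unity $\lambda\in\Gm$ such that $g_{1}=\lambda g$ fixes $y$. Choose a $g_{1}$-invariant homogeneous $\ell\in\cO(C)$ of positive degree with $\ell(y)=1$. Let $X_{1}$ be the connected component of $\{\ell=1\}$ containing $y$. The action map $\Gm\times X_{1}\to C$ is \'etale, so $X_{1}$ is klt of dimension $n-1$. Put
$$W_{1}=X_{1}\cap\bigl(\{\eta=0\}\setminus C^{\circ}\bigr),\qquad H_{1}=X_{1}\cap\bigl(\{\eta=0\}\cup(C\setminus C^{\circ})\cup\mathcal{H}\bigr).$$
These sets are cut out by $\Gm$-invariant subsets of $C$. Hence $H_{1}\neq X_{1}$, and $W_{1}$ has codimension at least two and contains $\Sing X_{1}$. Induction gives $M$ and an arc $\gamma_{1}$ for $(X_{1},y,g_{1},W_{1},H_{1})$.

We have $g_{1}\circ\varphi_{h}=\varphi_{\chi h}\circ g_{1}$ for a root of unity $\chi$. Taking $M$ sufficiently divisible, we can write $\chi=\zeta_{M}^{j}$ with $j$ an arbitrarily large multiple of $d$. Define
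$$\alpha(t)=\varphi_{t^{j}}(\gamma_{1}(t)),\qquad\gamma=\pi\circ\alpha.$$
Then $\gamma(0)=x$ and $\alpha(\zeta_{M}t)=g_{1}(\alpha(t))$, so $\gamma(\zeta_{M}t)=g(\gamma(t))$. For large $j$ the arc $\alpha$ is not contained in $\mathcal{H}$, since $\gamma_{1}$ is not. By \eqref{eqflow} it is not contained in $C$. Thus $\gamma$ is not contained in $H$.
\end{stepa}

\begin{stepa}
We show that $\gamma$ moves off $W$.

On a small disc, write $\gamma_{1}$ as a limit of maps $\gamma_{1,i}$ to $X_{1}\setminus W_{1}$. For large $i$ their images are not contained in $H_{1}$, so we can choose $t_{i}\to0$ with $\gamma_{1,i}(t_{i})\in C^{\circ}$. Put $\alpha_{i}(t)=\varphi_{(t-t_{i})^{j}}(\gamma_{1,i}(t))$. By \eqref{eqflow},
$$\tau\circ\alpha_{i}=(t-t_{i})^{j}\,(\eta\circ\gamma_{1,i})^{2d}\cdot(\text{unit}).$$
At a zero $t$ of this function, the order is a multiple of $d$ and $\alpha_{i}(t)=\gamma_{1,i}(t)\in C^{\circ}$. At any other point both $\tau$ and $\eta$ are nonzero, so $\pi(\alpha_{i}(t))\notin W$. By Lemma \ref{lemcone}, every germ of $\pi\circ\alpha_{i}$ moves off $W$.

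Fix a smaller closed disc on whose boundary $\beta\circ p\circ\gamma$ has no zero. On it, Lemma \ref{lempatch} shows that $\pi\circ\alpha_{i}$ is a limit of maps to $X\setminus W$ for all large $i$. Since $\pi\circ\alpha_{i}\to\gamma$, the same holds for $\gamma$.\qedhere
\end{stepa}
\end{proof}

\begin{proof}[Proof of Proposition \ref{propage}]
Let $\mu\colon\widetilde{X}\to X$ be a resolution that is an isomorphism over $X_{\reg}$ and whose exceptional locus is a simple normal crossing divisor $\sum E_{j}$. After shrinking $X$, we may assume that $X$ is affine, that $rK_{X}\sim0$, and that $x\in\mu(E_{j})$ for all $j$. Take $W=\Sing X$, and choose $p$ and $\beta$ as above. Let $R$ be the ramification divisor of $p$.

Let $q\colon X'\to X$ be the index one cover. It is klt, it is \'etale over $X_{\reg}$, and it has a single point over $x$. There are a generator $\omega$ of $\cO(K_{X'})$ and a covering transformation $g$ with $g^{*}\omega=\zeta_{r}^{k}\omega$. Define $J\in\cO(X')$ by $(p\circ q)^{*}(dz_{1}\wedge\dots\wedge dz_{n})=J\omega$. Then $g^{*}J=\zeta_{r}^{-k}J$, and $J^{r}$ is a function on $X$ with divisor $rR$.

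\begin{stepb}
We construct a degenerating family of annuli.

Apply Lemma \ref{lemequiv} to $X'$, $g$, $q^{-1}(W)$ and $\{\beta\circ p\circ q=0\}$. We get an arc $\gamma$, with $M\geq2$. The map $(s_{1},u_{1})\mapsto q\bigl(\gamma(s_{1}+u_{1}^{M-1})\bigr)$ is invariant under $(s_{1},u_{1})\mapsto(\zeta_{M}s_{1},\zeta_{M}^{-1}u_{1})$. In terms of $s=s_{1}^{M}$, $u=u_{1}^{M}$ and $c=s_{1}u_{1}$, it gives a holomorphic family
$$\Phi_{c}\colon\cA_{c}=\{su=c^{M},\ |s|\leq\varrho,\ |u|\leq\varrho\}\to X.$$
Here $\varrho>0$ is small and fixed, and $c$ is sufficiently small. For $c\neq0$ the curve $\cA_{c}$ is an annulus with coordinate $s$, while $\cA_{0}$ is a union of two discs. We may assume that $\beta\circ p\circ\Phi_{0}$ vanishes only at the node.

On $\{s_{1}u_{1}=c\}$ with $c\neq0$, the function $s_{1}+u_{1}^{M-1}=(c+u_{1}^{M})/u_{1}$ has simple zeros. So a germ of $\Phi_{c}$ that meets $W$ is a reparametrization of $q\circ\gamma$. Hence all germs of $\Phi_{c}$ move off $W$.

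Let $re_{1}$ and $re_{2}$ be the winding numbers of $J^{r}\circ\Phi_{c}$ on the circles $|s|=\varrho$ and $|u|=\varrho$, each oriented by its own coordinate. They do not change under small perturbations of the map. By the argument principle, $e=e_{1}+e_{2}$ is the degree of the pullback of $R$ to $\cA_{c}$. Computing at $c=0$, we find
\begin{equation}\label{eqclass}
e_{1}=\frac{\ord(J\circ\gamma)}{M}\equiv-\frac{k}{r}\pmod{\Z}.
\end{equation}
Likewise, the number $m$ of zeros of $\beta\circ p\circ\Phi_{c}$ is independent of $c\neq0$.
\end{stepb}

\begin{stepb}
We enlarge the family.

Fix an integer $L\geq\max(m,n+e)$. Let $V$ be the space of linear combinations of $1,s,\dots,s^{L},u,\dots,u^{L}$ with coefficients in $\C^{n}$, so that $\dim V=n(2L+1)$. Let $B$ be a small ball around $0$ in $\C\times V$. For $w=(c,v)\in B$, the map $p\circ\Phi_{c}+v$ has a unique lift to $X$ close to $\Phi_{c}$ near each boundary circle. Let $\Sigma\subset B$ be the set of $w$ for which the two lifts extend to a holomorphic map $\Phi_{w}\colon\cA_{c}\to X$.

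Embed $X$ in an affine space, and write the two lifts as Laurent series $\sum y_{i}(w)s^{i}$ and $\sum y_{i}'(w)u^{i}$. The coefficients are holomorphic in $w$. We have $w\in\Sigma$ if and only if
$$y_{0}=y_{0}',\qquad y_{-i}=c^{Mi}y_{i}',\qquad y_{-i}'=c^{Mi}y_{i}\quad(i>0).$$
In that case $\Phi_{w}=\sum_{i\geq0}y_{i}s^{i}+\sum_{i>0}y_{i}'u^{i}$. By the identity theorem this map takes values in $X$ and lifts $p\circ\Phi_{c}+v$. So $\Sigma$ is a closed analytic subset of $B$, and the $\Phi_{w}$ form a holomorphic family. Put
$$\Sigma^{\circ}=\{w\in\Sigma\mid c\neq0,\ \Phi_{w}(\cA_{c})\subset X_{\reg}\}.$$
The preimage of $W$ avoids the boundary circles, so it is proper over $\Sigma$. Hence $\Sigma\setminus\Sigma^{\circ}$ is analytic, and the closure $\overline{\Sigma^{\circ}}$ is a union of irreducible components of $\Sigma$.

By Lemma \ref{lempatch}, $(c,0)\in\overline{\Sigma^{\circ}}$ for all small $c\neq0$. Therefore $0\in\overline{\Sigma^{\circ}}$. In particular $\Sigma^{\circ}$ is not empty. As $R$ is Cartier on $X_{\reg}$, it follows that $e\in\Z$.
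\end{stepb}

\begin{stepb}
We show that
\begin{equation}\label{eqdim}
\dim\bigl(\overline{\Sigma^{\circ}}\cap\{c=0\}\bigr)\geq\dim V-e.
\end{equation}

Let $w=(c,v)\in\Sigma^{\circ}$. Global vector fields on $X$ generate the tangent space at each smooth point, and vector bundles on an annulus are trivial. So there are vector fields $\xi_{1}(s),\dots,\xi_{n}(s)$ on $X$, holomorphic in $s\in\cA_{c}$, that form a basis at $\Phi_{w}(s)$. For small $h\in\C^{n}$, let $\Theta(s,h)$ be the image of $\Phi_{w}(s)$ under the time one flow of $\sum h_{i}\xi_{i}(s)$.

Let $\mathcal{B}$ be the Banach space of continuous maps $\cA_{c}\to\C^{n}$ that are holomorphic in the interior. The map $h\mapsto p\circ\Theta(\cdot,h(\cdot))$ from a neighborhood of $0\in\mathcal{B}$ to $\mathcal{B}$ is holomorphic. Its derivative at $0$ is multiplication by a matrix whose determinant has divisor $\Phi_{w}^{*}R$. The derivative is therefore injective, with closed image of codimension $e$.

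By the implicit function theorem, the maps having a lift close to $\Phi_{w}$ contain a submanifold of $\mathcal{B}$ of codimension $e$ through $p\circ\Phi_{w}$. Intersect it with $p\circ\Phi_{c}+V$. We see that the fiber of $\Sigma^{\circ}$ over $c$ has dimension at least $\dim V-e$ at $w$. Upper semicontinuity of fiber dimension on $\overline{\Sigma^{\circ}}$ gives \eqref{eqdim}.
\end{stepb}

\begin{stepb}
We define $a$ and $a'$ and find their classes modulo $\Z$.

Choose a connected manifold $Z\subset\overline{\Sigma^{\circ}}\cap\{c=0\}$ with $\dim Z\geq\dim V-e$. Let $\Delta=\{|s|<\varrho\}$ be the interior of the first disc of $\cA_{0}$. The family $Z\times\Delta\to X$ lifts meromorphically to $\widetilde{X}$. The indeterminacy locus has codimension at least two and is proper over $Z$. After replacing $Z$ by a suitable open subset, we may assume that the lift is holomorphic. We may also assume that the pullback of $E_{j}$ equals $\nu_{j}\{s=0\}$ near $Z\times\{0\}$, for integers $\nu_{j}\geq0$. Define $\nu_{j}'$ in the same way from the second disc, and put
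$$a=\sum\nu_{j}A_{X}(E_{j}),\qquad a'=\sum\nu_{j}'A_{X}(E_{j}).$$
Both numbers lie in $S$.

Fix $w\in Z$, and let $\psi\colon\Delta\to\widetilde{X}$ be the lift of the first disc of $\Phi_{w}$. The $\Q$-divisor $\psi^{*}\mu^{*}R$ has degree $e_{1}$. Near any $s\neq0$, the map $\mu\circ\psi$ is a limit of maps to $X_{\reg}$, because $w\in\overline{\Sigma^{\circ}}$. By Rouch\'e's theorem, the coefficient of $\psi^{*}\mu^{*}R$ at such a point is an integer. So its coefficient at $0$ is congruent to $e_{1}$.

The Jacobian divisor of $p\circ\mu$ is the integral divisor $K_{\widetilde{X}/X}+\mu^{*}R$. Taking its order along $\psi$ at $0$, and using \eqref{eqclass}, we get $a\equiv-e_{1}\equiv k/r$. In the same way $a'\equiv-e_{2}\equiv e_{1}\equiv-k/r$.
\end{stepb}

\begin{stepb}
We bound the tangent space $T_{w}Z\subset V$.

Take local coordinates $x_{j}$ at $\psi(0)$ adapted to $\sum E_{j}$. Let $\mathcal{T}\subset\psi^{*}T_{\widetilde{X}}$ be the subsheaf of sections whose $x_{j}$-component vanishes at $0$ to order at least $\nu_{j}$, for each $E_{j}=\{x_{j}=0\}$ through $\psi(0)$. Differentiating the family of discs along a vector of $T_{w}Z$ gives a section of $\mathcal{T}$.

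The differential of $p\circ\mu$ embeds $\mathcal{T}$ in $\cO_{\Delta}^{n}$ with colength
$$l_{1}=\sum\nu_{j}+\deg\psi^{*}K_{\widetilde{X}/X}+e_{1}\geq a+e_{1}.$$
The inequality holds because $X$ is canonical, so $K_{\widetilde{X}/X}\geq0$. The second disc gives a subsheaf of colength $l_{2}\geq a'+e_{2}$. Each $v\in T_{w}Z$ restricts to sections of these two subsheaves.

The polynomial vectors of degree at most $i$ span an increasing sequence of subspaces of $\cO_{\Delta}^{n}/\mathcal{T}$, which grows strictly until it fills the quotient. So lying in $\mathcal{T}$ imposes at least $\min(l_{1},L+1)$ conditions on polynomial vectors of degree at most $L$. Restriction to the two discs embeds $V$, with codimension $n$, in the space of pairs of such vectors. By \eqref{eqdim}, $T_{w}Z$ has codimension at most $n+e$ in that space. Hence
$$\min(l_{1},L+1)+\min(l_{2},L+1)\leq n+e.$$
Since $L\geq n+e$, this gives $l_{1}+l_{2}\leq n+e$, and so $a+a'\leq n$.\qedhere
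\end{stepb}
\end{proof}

\section{Divisors of log discrepancy close to two}\label{sec4}

\begin{lem}\label{lemweight}
Let $Y$ be a projective terminal variety, and let $Z\subset Y$ be a closed subset of codimension at least two containing $\Sing Y$. Let $t$ be the number of prime divisors $E$ over $Y$ with center in $Z$ and $A_{Y}(E)=2$.

Then $\dim\operatorname{gr}^{W}_{4}H^{3}(Y\setminus Z)\leq t$.
\end{lem}

\begin{proof}
Let $\mu\colon\widetilde{Y}\to Y$ be a projective resolution that is an isomorphism over $Y_{\reg}$, and such that the preimage of each irreducible component of $\Sing Y$ is a divisor. Recall that $\Sing Y$ has codimension at least three.

\begin{stepc}
We reduce to a statement about strata of codimension three.

Let $IC$ be the intersection complex of $Y$, normalized to be $\Q$ in degree zero on $Y_{\reg}$. There is an exact sequence
$$IH^{3}(Y)\to H^{3}(Y\setminus Z)\to H^{4}_{Z}(Y,IC).$$
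By the decomposition theorem \cite{bbd}, the first map factors through $H^{3}(\widetilde{Y})$, so its image has weight three. It is therefore enough to show that $\dim H^{4}_{Z}(Y,IC)\leq t$.

Take an algebraic Whitney stratification with connected strata in which $Z$ and $\Sing Y$ are unions of strata. Refine it so that the sheaves $R^{k}\mu_{*}\Q$ are locally constant on the strata. Then
$$\dim H^{4}_{Z}(Y,IC)\leq\sum_{V\subset Z}\dim H^{4}(V,i_{V}^{!}IC).$$
If $V$ has codimension $c$, then $i_{V}^{!}IC$ lies in degrees at least $c+1$. So strata with $c\geq4$ contribute nothing. A stratum with $c=2$ lies in $Y_{\reg}$ and contributes one, and blowing it up gives a divisor counted by $t$. A stratum with $c=3$ in $Y_{\reg}$ contributes nothing.

Let $V\subset\Sing Y$ have codimension three. Its link $\Lambda$ is a compact oriented $5$-manifold, and $V$ contributes $\dim H^{3}(\Lambda)^{\pi_{1}(V)}$. It remains to find at least this many divisors with center $\overline{V}$ and log discrepancy two.
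\end{stepc}

\begin{stepc}
We interpret this number in terms of local class groups (cf.~\cite[Section 12.1]{km92}).

Let $Y_{v}$ be a small Stein neighborhood of $v\in V$. We have $H^{2}(\Lambda)=H^{2}(Y_{v}\cap Y_{\reg})=IH^{2}(Y_{v})$. By the decomposition theorem, the restriction map from $H^{2}(\mu^{-1}Y_{v})$ to this group is surjective. Its kernel is spanned by exceptional divisors. As $Y$ has rational singularities, the exponential sequence gives $\operatorname{Pic}(\mu^{-1}Y_{v})=H^{2}(\mu^{-1}Y_{v},\Z)$. Hence $H^{2}(\Lambda)$ is the class group of the analytic germ $(Y,v)$, tensored with $\Q$.

We use the following fact \cite[12.1.4]{km92}. For a proper bimeromorphic morphism between spaces with rational singularities, a line bundle of degree zero on all curves in a fiber has a power that is trivial near that fiber. It shows that $H_{2}(\mu^{-1}(v))$ is spanned by algebraic curves. For very general $v$, each such curve deforms over a generically finite cover of $V$, so its class has a finite monodromy orbit. Thus $\pi_{1}(V)$ acts on $H^{2}(\Lambda)$ through a finite group. By Poincar\'e duality, the contribution of $V$ is
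$$\kappa=\dim H^{2}(\Lambda)^{\pi_{1}(V)}.$$
\end{stepc}

\begin{stepc}
We produce $\kappa$ divisors.

An invariant class is represented locally along $V$ by an analytic $\Q$-divisor $D$, unique up to $\Q$-Cartier divisors. On a klt complex analytic space, the algebra $\bigoplus_{m\geq0}\cO(mD)$, with $m$ sufficiently divisible, is locally finitely generated \cite{fujino}. Its relative $\operatorname{Proj}$ is a small modification on which $D$ is $\Q$-Cartier. This modification depends only on the class of $D$, so the local modifications glue. Repeating this for a basis of the invariant classes, we get a small modification $Y'\to Y_{\reg}\cup V$ on which all of them are $\Q$-Cartier.

The fiber of $Y'$ over a general $v\in V$ has dimension at most one. Let $\Gamma_{1},\dots,\Gamma_{h}$ be the components of the exceptional locus that have codimension two and dominate $V$. The curves of $\Gamma_{i}$ over $v$ are permuted transitively by monodromy, so an invariant class has the same degree on all of them. This defines a linear map $H^{2}(\Lambda)^{\pi_{1}(V)}\to\Q^{h}$. A class in the kernel is $\Q$-Cartier at $v$ by the fact quoted above, and so is zero. Thus $\kappa\leq h$.

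The space $Y'$ is terminal and crepant over $Y$. Blowing up $\Gamma_{1},\dots,\Gamma_{h}$ gives $h$ distinct divisors with center $V$ and log discrepancy two. A divisor with center $V$ that is exceptional over $\widetilde{Y}$ has log discrepancy greater than two, since its center on $\widetilde{Y}$ lies in the support of $K_{\widetilde{Y}/Y}$. So our $h$ divisors are components of $\mu^{-1}(V)$. In particular they are algebraic, and they are counted by $t$.\qedhere
\end{stepc}
\end{proof}

\begin{prop}\label{propcount}
Let $X$ be a smooth projective variety, and put $\rho=\rho(X)$ and $N=\rho\,(b_{4}(X)+\rho)$. Let $X\dashrightarrow Y$ be a finite sequence of steps of a $K_{X}$-MMP. Suppose that all its divisorial contractions have discrepancy at least $\delta$, where $0<\delta\leq1$.

Then fewer than $N$ prime divisors $E$ over $Y$ satisfy $A_{Y}(E)<2+\delta$ and $A_{Y}(E)\notin\Z$.
\end{prop}

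\begin{proof}
We use the notation of \ref{saymmp}, and put $n=\dim X$.

\begin{stepd}\label{stepcomp}
We show that $X\setminus U$ has at most $b_{4}(X)+\rho-1$ irreducible components of codimension two.

A divisor $E$ with center in $Y\setminus U$ and $A_{Y}(E)=2$ has $A_{X}(E)=1$, so it is one of the contracted divisors. Lemma \ref{lemweight} gives $\dim\operatorname{gr}^{W}_{4}H^{3}(U)\leq\rho-1$. Consider the exact sequence of mixed Hodge structures
$$H^{3}(U)\to H^{4}_{X\setminus U}(X)\to H^{4}(X).$$
The middle term is $H_{2n-4}(X\setminus U)$. The classes of the components of codimension two are linearly independent in it, as one sees by restricting to the Borel--Moore homology of disjoint open subsets of these components. They span a substructure of weight four. Its intersection with the image of $H^{3}(U)$ has dimension at most $\rho-1$, which proves the claim.
\end{stepd}

\begin{stepd}
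We count the divisors.

Let $E$ be as in the statement. Then $A_{X}(E)<A_{Y}(E)<3$. If $A_{X}(E)=1$, then $E$ is contracted, and there are at most $\rho-1$ such divisors.

Otherwise $E=E_{\Gamma}$ for some $\Gamma\subset X$ of codimension two. Let $X_{j}\dashrightarrow X_{j+1}$ be the first step whose exceptional locus contains the center of $E$. Then $X\dashrightarrow X_{j}$ is an isomorphism at the generic point of $\Gamma$. If this step contracted a divisor $D$, we would have $A_{Y}(E)\geq2+\delta\operatorname{mult}_{\Gamma}D\geq2+\delta$. So the step is a flip.

The divisorial contractions cut the sequence into at most $\rho$ runs of consecutive flips. Suppose that our flip belongs to the run ending at $X_{l}$, and let $U_{l}$ be the open set attached to $X\dashrightarrow X_{l}$. Then $\Gamma\subset X\setminus U_{l}$. The divisorial components of $X\setminus U_{l}$ were contracted before this run, so none of them contains $\Gamma$, by the choice of $j$. Hence $\Gamma$ is an irreducible component of $X\setminus U_{l}$.

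By Step \ref{stepcomp} applied to $X\dashrightarrow X_{l}$, each run accounts for at most $b_{4}(X)+\rho-1$ subvarieties $\Gamma$. The total is at most $\rho-1+\rho\,(b_{4}(X)+\rho-1)=N-1$.\qedhere
\end{stepd}
\end{proof}

The next lemma supplies the number $\delta$. Its proof is the usual argument for the length of extremal rays.

\begin{lem}\label{lemgap}
Let $f\colon Y\to Y'$ be a $K_{Y}$-negative extremal divisorial contraction of a projective $\Q$-factorial terminal fivefold. If $IK_{Y}$ is Cartier, then $f$ has discrepancy greater than $1/(8I)$.
\end{lem}

\begin{proof}
Write $K_{Y}=f^{*}K_{Y'}+\delta D$. Let $F$ be a connected component of a general fiber of $D^{\nu}\to f(D)$, where $D^{\nu}$ is the normalization. Then $F$ is normal of dimension $d$, with $1\leq d\leq4$. The divisor $L=-(K_{Y}+D)|_{F}$ is ample. Adjunction gives $-L=K_{F}+\Delta_{F}$ with $\Delta_{F}\geq0$, so $-K_{F}\cdot L^{d-1}\geq L^{d}>0$.

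By the theorem of Miyaoka and Mori \cite[II.5.8]{kollar-rc}, $F$ contains a rational curve $C$ with
$$L\cdot C\leq2d\,\frac{L^{d}}{-K_{F}\cdot L^{d-1}}\leq8.$$
Hence $0<-D\cdot C<8$, while $-K_{Y}\cdot C\geq1/I$. The lemma follows from $K_{Y}\cdot C=\delta\,D\cdot C$.
\end{proof}

\section{Proofs of the main results and the corollary}\label{sec5}

\subsection{Proof of Theorem \ref{thm4}}
\begin{proof}
Let $y\in Y$ be a closed point of index $r$. For $0<k<r$, take $a$ and $a'$ from Proposition \ref{propage}. They are not integers and $a+a'\leq4$, so one of them is less than two. Since $Y$ is terminal, every generator of $S$ is greater than one. So this number is the log discrepancy of a single exceptional divisor $E$, and $A_{Y}(E)\equiv\pm k/r$ modulo $\Z$.

As $A_{X}(E)\leq A_{Y}(E)<2$, the divisor $E$ lies on $X$ and is contracted. There are at most $\rho(X)-1$ such divisors, and each serves at most two values of $k$. Hence $r-1\leq2(\rho(X)-1)$.
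\end{proof}

\subsection{Proof of Theorem \ref{thm5}}
\begin{proof}
Suppose first that all divisorial contractions in $X\dashrightarrow Y$ have discrepancy at least $\delta$, where $0<\delta\leq1$. We claim that every closed point of $Y$ has index
\begin{equation}\label{eqindex}
r<2N/\delta.
\end{equation}
A divisor exceptional over $Y$ is either exceptional over $X$ or contracted at some step. In both cases $A_{Y}(E)\geq1+\delta$.

For an integer $k$ with $0<k<\delta r$, take $a$ and $a'$ from Proposition \ref{propage}, so that $a+a'\leq5$. Either $a\leq2+k/r$, or $a\geq3+k/r$ and then $a'\leq2-k/r$. So one of the two numbers is less than $2+\delta$. It is nonzero and less than $2(1+\delta)$, so it is the log discrepancy of a single divisor. That divisor is counted in Proposition \ref{propcount}, and it serves at most two values of $k$. Hence $\delta r-1\leq2(N-1)$, which proves \eqref{eqindex}.

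We now show, by induction on $l$, that $I_{l}K_{Y}$ is Cartier whenever the sequence contains $l$ divisorial contractions. For $l=0$, use \eqref{eqindex} with $\delta=1$.

Let $l>0$. Each $I_{j}$ divides $I_{j+1}$. By induction, $I_{l-1}$ times the canonical divisor is therefore Cartier on the source of each divisorial contraction in the sequence. Lemma \ref{lemgap} allows us to take $\delta=1/(8I_{l-1})$. By \eqref{eqindex}, every index on $Y$ is less than $16NI_{l-1}$, and so divides $I_{l}$.

Since $l\leq\rho-1$, the theorem follows.
\end{proof}

\subsection{Proof of Corollary \ref{corgen}}
\begin{proof}
By \cite{bchm}, some $K_{X}$-MMP ends with a minimal model $Y$. Put $I=(2\rho(X)-1)!$ if $n\leq4$, and $I=I_{\rho(X)-1}$ if $n=5$. By Theorems \ref{thm4} and \ref{thm5}, $IK_{Y}$ is Cartier. It is nef, and $2IK_{Y}-K_{Y}$ is nef and big. Koll\'ar's effective base point free theorem \cite{kollar-bpf} shows that $|m_{0}K_{Y}|$ is free for
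$$m_{0}=2(n+2)!\,(n+2)\,I.$$

On the canonical model $Y^{c}$, the divisor $m_{0}K_{Y^{c}}$ is therefore Cartier, ample and free. Kawamata--Viehweg vanishing gives $H^{i}(Y^{c},\cO(lK_{Y^{c}}))=0$ for $i>0$ and $l\geq2$. So for $l\geq nm_{0}+2$, the sheaf $\cO(lK_{Y^{c}})$ is $0$-regular with respect to $m_{0}K_{Y^{c}}$. By Castelnuovo--Mumford regularity, the multiplication map
$$H^{0}(X,m_{0}K_{X})\otimes H^{0}(X,lK_{X})\to H^{0}(X,(l+m_{0})K_{X})$$
is surjective for these $l$. Hence the canonical ring is generated in degrees at most $(n+1)m_{0}+1$.

Finally, $I^{n}\operatorname{vol}(K_{X})=(IK_{Y})^{n}$ is an integer. So the three assertions hold with $m=98\cdot7!\cdot I^{5}$ for $n=5$, and in general with any common multiple $m$ of $(n+2)m_{0}$ and $I^{n}$. For $n\leq4$ we take a common multiple of these numbers over the four possible dimensions.
\end{proof}

\end{document}
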